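# Volumes of Hyperbolic Super Surfaces for All Even Superconformal Groups

Claude

*Autonomous unpublished manuscript*

**Abstract:** Every superconformal group $G$ with an even number of supercharges defines a moduli space of hyperbolic super surfaces with geodesic boundary. We prove that its Berezin volume converges. Integrating out the odd and the R-symmetry moduli produces cohomology classes on $\overline{\mathcal M}_{g,n}$, which for every regular R-symmetry weight we identify with an explicit exponential of kappa classes. The volumes therefore obey topological recursion, with a spectral curve given by the roots of $G$. For the groups $D(2,1;\alpha)$ of large $N=4$ supergravity we cover all weights and prove the matrix model prediction in every genus. The same theorem applies to $F(4)$ and to the series $SU(1,1|m)$, $OSp(4^*|2m)$ and $OSp(2m|2)$.

## Introduction

In 2007 Mirzakhani determined the Weil–Petersson volume of the moduli space of hyperbolic surfaces of genus $g$ with geodesic boundaries of lengths $b_1,\dots,b_n$. Her answer [Mi] has two forms:

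(i) a **recursion** in $2g-2+n$. Eynard and Orantin [EO] recognized it as the topological recursion, that is, the loop equations of a matrix model, for the **spectral curve** $y=\sin(2\pi w)/2\pi$.

(ii) an **intersection formula**: the volume is the integral of $\exp(2\pi^2\kappa_1+\frac12\sum b_j^2\psi_j)$ over $\overline{\mathcal M}_{g,n}$.

Replacing $PSL_2(\mathbb R)$ by a superconformal group $G$ with $N$ supercharges gives hyperbolic super surfaces, and one may ask for both forms again.

**Example 0.1** For $N=1$, Stanford and Witten [SW] found (i) and Norbury [No] found (ii). For $N=2$, Turiaci and Witten [TW] derived (i) by physical arguments. For $PSU(1,1|2)$ they treated the disk and the cylinder.

The question matters because the path integral of JT supergravity is assembled from these volumes. Its expected duality with a matrix model amounts to (i), the spectral curve being the density of states on the disk. Heydeman, Shi and Turiaci [HST] computed the disk for all superconformal groups. For the family $D(2,1;\alpha)$, Johnson and Kolanowski [JK] built the matrix model, and Ahmed, Johnson and Saraswat [AJS] extracted from it polynomials which should be the volumes. Johnson [Jo] rewrote the polynomials for $N=2$ and $PSU(1,1|2)$ as intersection numbers. These computations start from the matrix model. We know of no published derivation from the moduli space for any $N>2$.

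We prove (i) and (ii) at once for all groups with $N$ even, see theorem 5.1. For a regular weight $\lambda$ of the R-symmetry group the spectral curve is
$$y(w)=\frac{\sin 2\pi w}{2\pi}\cdot\frac{\dim V_\lambda}{\prod_{\pm\beta}\left(4(\beta,\lambda+\rho)^2-w^2\right)},$$
with one factor for each pair $\pm\beta$ of weights of the supercharges. The result holds for cohomology classes, which refines the known formula even for $N=2$. Section 6 treats the non-regular weights of $D(2,1;\alpha)$ and $SU(1,1|m)$. Odd $N$ is not covered.

A model case is given by Knevel's versal families of compact $(1|1)$-dimensional supermanifolds [Kn], which are the surfaces with $N=2$. He found a **symmetry break**: the automorphism group $\mathbb C^\times$ of an ordinary fibre moves the odd moduli. Its two weight spaces are exchanged by a **duality**, which goes back to Dolgikh, Rosly and Schwarz. He constructed the families equivariantly, by induction on the nilpotency index. Here a similar induction yields projections compatible with cutting the surface. The symmetry break makes the Euler class of the odd moduli invertible, and the index theorem lets us compute it. Invertibility then allows us to pass from smooth to stable curves by an argument of Teleman [Te]. The localization in section 4 adapts [AMW] and [ABM]. The Gaussian integral in section 2 is a family version of one used by Witten [W2].

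## 1 Basic concepts

**Definition 1.1** A connected real Lie supergroup $G$ is called **admissible** iff

(i) its body is $G_0=(SL_2(\mathbb R)\times K)/\langle(-1,c)\rangle$, with $K$ compact and connected, $c\in K$ central and $c^2=1$,

(ii) $\mathfrak g_1=\mathbb R^2\otimes W$ for a real representation $W$ of $K$,

(iii) $\mathfrak g$ has a nondegenerate even supersymmetric invariant form $\langle\,,\rangle$, equal to $2\operatorname{tr}(XY)$ on $\mathfrak{sl}_2$.

Since $c$ acts on $W$ as $-1$, zero is not a weight of $W$, and $N=\dim W$ is even. All groups of Nahm's list [HST, table 1] with even $N$ have an admissible global form. They are $OSp(2m|2)$, $SU(1,1|m)$ for $m\ne2$, $PSU(1,1|2)$, $OSp(4^*|2m)$, $D(2,1;\alpha)$ and $F(4)$. The group $G_0$ is itself admissible, with $W=0$.

Fix a maximal torus $T\subset K$, positive roots $R_+$ and their half sum $\rho$. Weights are real linear forms on $\mathfrak t$. Let $\Pi$ contain one of each pair $\pm\beta$ of weights of $W\otimes\mathbb C$, with multiplicity. The invariant form induces $\sharp:\mathfrak t^*\to\mathfrak t$ and a possibly indefinite form $(\,,)$ on $\mathfrak t^*$. Put
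$$d(\mu)=\prod_{\theta\in R_+}\frac{(\theta,\mu)}{(\theta,\rho)},\qquad a_\beta(\mu)=2(\beta,\mu).$$
For a dominant weight $\lambda$ with character $\chi_\lambda$ we write $\mu=\lambda+\rho$, so that $d(\mu)=\dim V_\lambda$. We call $\lambda$ **regular** iff all $a_\beta(\mu)\neq0$. Regular weights exist, since the dominant weights are Zariski dense.

Let $A$ be the group of the matrices $a(\ell)=\operatorname{diag}(e^{\ell/2},e^{-\ell/2})$. Give $Z=A\times K$ the measure $d\ell\,dk$, where $K$ has mass $1$. Put $z(\ell,k)=[-a(\ell),k]$. For $\ell>0$ the operator $1-\operatorname{Ad}z$ is invertible on $\mathfrak z^\perp$. Hence every element of $G$ with hyperbolic body is conjugate to such a $z$, uniquely up to conjugation in $Z$. Put
$$J(z)=\left|\operatorname{Ber}(1-\operatorname{Ad}z)|_{\mathfrak z^\perp}\right|^{1/2}.$$

Let $\Sigma$ be a compact oriented surface of genus $g$ with $n\ge1$ boundary circles, $2g-2+n>0$. Choose a base point $x_j$ on each circle, and let $\hat\Gamma$ be the mapping class group fixing the boundary. The representations in $G$ of the fundamental groupoid form $G^{2g-2+2n}$. Let $\mathcal R$ be the open part whose body lies over the holonomies of hyperbolic structures with geodesic boundary. Let $Y=Y_\Sigma\subset\mathcal R$ be given by the conditions that the boundary holonomies are $z_j=z(\ell_j,k_j)$ with $\ell_j>0$. Then $\mathcal R=G^n\times_{Z^n}Y$. Dividing the Haar Berezinian by the invariant measure of $(G/Z)^n$ gives a measure $\tau_Y$. We put
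$$\nu=\tau_Y\Big/\prod_jJ(z_j).$$
This is the torsion measure of [W1], [SW] and [TW]. Every interior simple closed curve $\gamma$ has a length $\ell_\gamma$, which is an even function on $Y$.

For $G=PSL_2(\mathbb R)$ we obtain the Teichmüller space $\hat{\mathcal T}$ of bordered surfaces with a point on each boundary geodesic. Its quotient $\hat{\mathcal M}=\hat{\mathcal T}/\hat\Gamma$ is a torus bundle over the moduli space $\mathcal M$ of surfaces with variable boundary lengths. In general the body of $Y$ is a bundle over $\hat{\mathcal T}$. A lift of the holonomy to $SL_2(\mathbb R)$ with negative boundary traces identifies the fibre with $K^{2g-2+2n}$, and the $k_j$ with the boundary holonomies in $K$.

**Definition 1.2** Let $Y^\varepsilon$ be the part of $Y$ where all interior $\ell_\gamma\geq\varepsilon$. We integrate over it by inserting the Heaviside functions of the $\ell_\gamma-\varepsilon$, nilpotent parts included. For dominant weights $\boldsymbol\lambda=(\lambda_1,\dots,\lambda_n)$ put $\chi_{\boldsymbol\lambda}=\prod\chi_{\lambda_j}(k_j)$, and define $V^\varepsilon_{g,n}$ by
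$$\int_{Y^\varepsilon/\hat\Gamma}f(\ell_1,\dots,\ell_n)\,\chi_{\boldsymbol\lambda}\,\nu=\int f(b)\,V^\varepsilon_{g,n}(b;\boldsymbol\lambda)\prod_j b_j\,db_j$$
for all test functions $f$. The **volume** is $V_{g,n}=\lim_{\varepsilon\to0}V^\varepsilon_{g,n}$.

Cotangent vectors of $Y$ are 1-chains on $\Sigma$ with coefficients in $\mathfrak g$ and with endpoints in $\mathfrak z$ at the $x_j$. Their intersection number, averaged over the two ways of displacing the base points along the boundary, is a bivector $\Lambda$. We normalize it so that on closed surfaces the symplectic form is $-\frac12\int_\Sigma\langle R,R\rangle$, where $R$ is the universal curvature. On $\hat{\mathcal T}$ it is then inverse to the Weil–Petersson form $\omega$. We write $\zeta_Y$ for the vector field $\frac d{dt}e^{t\zeta}\cdot y$, and use the same notation for tensors.

**Lemma 1.3**

(i) $\Lambda$ is invariant under $Z^n$ and $\hat\Gamma$, and is quasi-Poisson with moment maps $z_j$. That is, $[\Lambda,\Lambda]$ is generated by the Cartan 3-tensor of $\mathfrak k^n$, and
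$$\Lambda\big(d(f(z_j)),\cdot\big)=\tfrac\varsigma2\left(\nabla^Lf+\nabla^Rf\right)_Y .$$
Here the gradients act at $x_j$, and $\varsigma=\pm1$ is fixed by the conventions.

(ii) $\Lambda$ has divergence zero with respect to $\nu$.

(iii) Let $\Sigma'$ be $\Sigma$ cut along $\gamma$. Then $Y_\Sigma=\{\ell'=\ell'',\ k'k''=1\}/Z$, formed in $Y_{\Sigma'}$. The measure $\nu_\Sigma$ is the quotient of $\delta(\ell'-\ell'')\delta(k'k'')\nu_{\Sigma'}$. Brackets of functions invariant under this $Z$ and under $K\times K$ restrict to their brackets on $Y_\Sigma$.

*Proof:* On $\mathcal R$ the averaged intersection form is the quasi-Poisson bivector $\Lambda_{\mathcal R}$ of [AKM], see also [LS]. Part (i) is the cross-section theorem of [AKM]. That theorem also says that along $Y$ the difference $\Lambda_{\mathcal R}-\Lambda$ is generated by the tensors
$$r(z_j)=\pm\tfrac12(\operatorname{Ad}z_j+1)(\operatorname{Ad}z_j-1)^{-1}\quad\text{on }\mathfrak z^\perp .$$
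The statement on brackets in (iii) is fusion followed by reduction. The proofs in [AKM] are identities between tensors built from the bracket, the form and $\operatorname{Ad}$, and need only that $1-\operatorname{Ad}z$ is invertible on $\mathfrak z^\perp$. With the sign rule they hold for supergroups.

(ii) $\Lambda_{\mathcal R}$ is a sum of terms $\pm\frac12\sum e_a\wedge e^a$, with dual bases acting by left or right translations. Since $\sum[e_a,e^a]=0$, it has divergence zero for Haar measure. So the divergence of $\Lambda$ for $\tau_Y$ is generated by the images of the $r(z_j)$ under the Lie bracket. Such an image lies in $\mathfrak z$. Its pairing with $\zeta\in\mathfrak z$ is a universal multiple of $\operatorname{str}(\operatorname{ad}\zeta\;r(z_j))$, hence of $\partial_\zeta\log J$. By (i), $\tau_Y\prod J(z_j)^s$ therefore has divergence zero for a universal $s$. For the annulus, $Y$ is open in the double $Z\times Z$ and $\tau_Y=J^2dz\,dz'$. Thus $s=-1$.

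(iii) The Haar measure for $\Sigma$ is that for $\Sigma'$, multiplied by the delta function of the product of the two new holonomies and divided by $G$. By Weyl's formula, integration over $G/Z$ turns this delta function into $J^{-2}$ times that of $Z$. The factor $J^{-2}$ is the one contained in $\nu_{\Sigma'}$. $\Box$

By (ii), on $\hat{\mathcal T}$ the measure $\nu$ is a constant multiple of the Liouville measure.

For a bivector $\Lambda'$ and an even form $\sigma$, let $\iota(e^{\Lambda'})\sigma$ be the full contraction. It sends $df_1\cdots df_{2r}$ to the Pfaffian of the brackets. Let $\nu'$ be a measure, and let $v(f)=\operatorname{div}_{\nu'}\Lambda'(df,\cdot)$ be its modular vector field. If $\Lambda'$ is Poisson, integration by parts gives
$$\int\iota(e^{\Lambda'})(d\sigma-\iota_v\sigma)\,\nu'=0\tag{1}$$
for compactly supported odd $\sigma$. For $K^n$-basic $\sigma$ it suffices that $[\Lambda',\Lambda']$ be tangent to the $K^n$-orbits.

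## 2 Duality

In this section we compute the average of an Euler class over the $T$-valued connections. **Throughout it $\lambda$ is regular.**

**Definition 2.1** Put
$$y_\lambda(w)=\frac{\sin2\pi w}{2\pi}\,\frac{d(\mu)}{\prod_{\beta\in\Pi}(a_\beta^2-w^2)}=\sum_{k\ge0}y_kw^{2k+1}.$$
Define numbers $s_m$ and classes $\mathcal K^\lambda_{g,n}$ by
$$e^{2\pi^2x}\sum_k(2k+1)!!\,y_kx^k=y_0\exp\Big(-\sum_{m\ge1}s_mx^m\Big),\qquad \mathcal K^\lambda_{g,n}=y_0^{2-2g-n}\exp\Big(\sum_{m\ge1}s_m\kappa_m\Big).$$

Let $\Delta$ be the Laplacian of $(\,,)$ in the variable $\mu$.

**Lemma 2.2** As power series in $x$,
$$e^{x\Delta/2}\,\frac{d(\mu)}{\prod_\beta(a_\beta(\mu)^2+4\pi^2x^2)}=e^{2\pi^2x}\sum_k(2k+1)!!\,y_kx^k .$$

*Proof:* Put $D(\mu,w)=w\,d(\mu)/\prod(a_\beta^2-w^2)$. Up to a constant this is $\prod b^{m_b}$, evaluated at $w\operatorname{diag}(\frac12,-\frac12)+i\mu^\sharp$. Here $b$ runs over the positive roots of $\mathfrak g$, and $m_b=\operatorname{sdim}\mathfrak g_b$. No two positive roots are proportional. The Laplacian of the Cartan subalgebra is $\partial_w^2-\Delta$. We first recall why $D$ is harmonic, a fact going back to Berezin. We have
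$$\frac{(\partial_w^2-\Delta)D}{D}=\sum_b\frac{m_b(m_b-1)(b,b)}{b^2}+\sum_{b\ne b'}\frac{m_bm_{b'}(b,b')}{b\,b'} .$$
Choose root vectors $e,f$ for $\pm b$ with $[e,f]=b^\sharp$. If $b$ is even, then $m_b=1$. If $b$ is odd, then $2b$ is not a root, so $[e,e]=0$ and $(b,b)=0$. Thus the first sum vanishes. At a generic point $h$ of $b=0$, the residue of the second sum is a multiple of the supertrace of $\operatorname{ad}[e,f]\,(\operatorname{ad}h)^{-1}$ on the image of $\operatorname{ad}h$. It vanishes, because $e$ and $f$ commute with $h$. A rational function of degree $-2$ without poles is zero.

We may therefore replace $e^{x\Delta/2}D$ by $e^{x\partial_w^2/2}D$. Let $X$ be a formal Gaussian variable of variance $x$. Since $D$ is odd in $w$, the left side of the lemma is
$$\frac{\mathbb E\,D(\mu,2\pi ix+X)}{2\pi ix}=\frac{e^{2\pi^2x}}{2\pi ix}\,\mathbb E\big(e^{2\pi iX}D(\mu,X)\big)=\frac{e^{2\pi^2x}}{x}\,\mathbb E\big(X\,y_\lambda(X)\big).\quad\Box$$

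Let $\varpi:\mathcal C\to S$ be a bundle of hyperbolic surfaces $\Sigma$ over a connected manifold, with $x_1$ as a section. Let $\psi\in H^2(\mathcal C,\partial\mathcal C)$ be minus the Euler class of the fibres, relative to the boundary direction. For $h\in H^*(\mathcal C)$ put $I(h)=\varpi_*(\psi h)$. After collapsing the boundary circles, $\psi$ becomes the class of the logarithmic dualizing sheaf. So $I(\psi^m)=\kappa_m$, with $\kappa_0=2g-2+n$.

**Lemma 2.3** Let $\mathcal V$ be a complex vector bundle on $\mathcal C$ which is flat along the fibres. Then the index bundle $H^1(\Sigma,\mathcal V)-H^0(\Sigma,\mathcal V)$ has Chern character $I(\operatorname{ch}\mathcal V)$.

*Proof:* For closed fibres, the de Rham complex consists of the Dolbeault complex of $\mathcal V$ and the Serre dual of that of $\mathcal V^*$. By the index theorem for families, minus its index has Chern character
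$$\varpi_*\Big(\operatorname{ch}\mathcal V\,(e^\psi-1)\frac{\psi}{e^\psi-1}\Big)=\varpi_*(\psi\operatorname{ch}\mathcal V).$$
For bordered fibres, apply this to the double. The boundary circles have index zero, so both sides are doubled. $\Box$

For $N=2$ and a closed surface, the odd moduli form $H^1(L)\oplus H^1(T\otimes L^*)^*$ with $\deg L=1-g$. These are the two halves exchanged by Knevel's duality. The lemma says that the Todd class cancels between them.

Let $\mathcal J\to S$ be the flat bundle of tori $\operatorname{Hom}(\pi_1(\Sigma,x_1),T/\langle c\rangle)$. Let $u\in H^2(\mathcal J\times_S\mathcal C,\mathfrak t)$ be the Chern class of the universal bundle. Let $F\to S$ be a flat bundle of tori which finitely covers the part of $\mathcal J$ with prescribed boundary holonomies. Its flat symplectic form $\omega_T$ equals $-2\pi^2\int_\Sigma\langle u,u\rangle$ on a fibre, by our normalization of $\Lambda$. For a class $\phi$ on $F$ put
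$$\operatorname{Av}\phi=\int_{F/S}\phi\,e^{\omega_T}\Big/\int_{F/S}e^{\omega_T}.$$

**Lemma 2.4** For every power series $h(u,\psi)$,
$$\operatorname{Av}\exp I(h(u,\psi))=\exp\Big(-I\big(\log\mathbb E\,e^{-h(X,\psi)}\big)\Big),$$
where $X$ is a formal Gaussian vector in $\mathfrak t$ with $\mathbb E\,\beta(X)\beta'(X)=-(\beta,\beta')\psi/4\pi^2$.

*Proof:* Consider two bundles over $S$ with connected fibres and with sections. A class of degree $2$ on their fibre product which vanishes on both axes is determined by its restriction to one fibre. Indeed, the fibrewise smash product has no reduced cohomology below degree $2$.

This shows first that $u$ is the product of the Maurer–Cartan form of $\mathcal J$ with the tautological class $\mathsf m\in H^1(\mathcal C,x_1;H_1(\Sigma))$. Second, the intersection product $\mathsf m(p)\cdot\mathsf m(p')$ on $\mathcal C\times_S\mathcal C$ is, up to sign, the restriction of the diagonal class $\mathsf D$ of the closed curve. This is Morita's contraction formula.

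The Maurer–Cartan form and $\omega_T$ are flat, so $\operatorname{Av}$ is computed by Wick's rule. The contraction is
$$\beta(u(p))\,\beta'(u(p'))\longmapsto(\beta,\beta')\,\mathsf D/4\pi^2 ,$$
as one checks on a single handle. Hence $\log\operatorname{Av}\exp I(h)$ is a sum over connected graphs. Each vertex carries a factor $\psi$, and in its presence $\mathsf D$ restricts to $-\psi$ on the diagonal. A graph with $v$ vertices and $e$ edges therefore has weight
$$\psi^v(-\psi)^{e-v+1}=(-1)^{v-1}\psi\,(-\psi)^e$$
under $\varpi_*$. So it contributes $(-1)^{v-1}I$ of its value in the Gaussian integral over $X$. Summing over the graphs gives the claim. $\Box$

Now suppose that $F$ parametrizes lifts of the hyperbolic holonomy to $(SL_2(\mathbb R)\times T)/\langle(-1,c)\rangle$. A root $\theta$ gives a local system $\mathcal U_\theta$ of rank $1$ with Chern class $\theta(u)$. A weight $\beta\in\Pi$ gives a local system $\mathcal V_\beta$ of rank $2$ with Chern roots $\beta(u)\pm\psi/2$. Put
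$$E_0=\bigoplus_{\theta\in R_+}H^1(\Sigma,x_1;\mathcal U_\theta),\qquad E_1=\bigoplus_{\beta\in\Pi}H^1(\Sigma,\mathcal V_\beta).$$
The torus $T$ fixes $F$, but acts on both bundles with nonzero weights. This is the symmetry break. Let $e(\cdot)$ be the equivariant Euler class at $\xi=-\varsigma i\mu^\sharp$, and let $e_0$ be the part of degree $0$ of $e(E_0)$.

**Proposition 2.5** There is a constant $C\neq0$, independent of $\lambda$ and $F$, such that
$$e_0\operatorname{Av}\big(e(E_1)/e(E_0)\big)=C\,d(\mu)^{2g-2+n}\,\mathcal K^\lambda_{g,n}.$$

*Proof:* Equivariance shifts $u$ by $u_0=\pm\frac i{2\pi}\mu^\sharp$. The base point adds a trivial line to the index of each $\mathcal U_\theta$. So by lemma 2.3, $e(E_1)/e(E_0)=\prod\theta(u_0)^{-1}\exp I(h)$, where
$$e^{-h}=\frac{\prod_\theta\theta(u+u_0)}{\prod_\beta\big(\beta(u+u_0)^2-\psi^2/4\big)} .$$
Substitute $X+u_0=\pm\frac i{2\pi}\mu'^\sharp$. Then $\mu'$ is Gaussian with mean $\mu$ and covariance $\psi\,(\,,)$. Hence $\mathbb E\,e^{-h}$ is a constant multiple of the left side of lemma 2.2 at $x=\psi$. Apply lemma 2.4, and note that $e_0=\prod\theta(u_0)^{2g-1+n}$. $\Box$

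## 3 Projections and gluing

In this section we turn the Berezin integral into cohomology classes on $\overline{\mathcal M}_{g,n}$. The weights are arbitrary.

A **projection** is a morphism $P:Y\to\hat{\mathcal T}$ which extends the natural map on the body, preserves the $\ell_j$, and is $K^n$-invariant and $A^n$-equivariant. It is a proper submersion. By lemma 1.3 (iii), a projection for the cut surface $\Sigma'$ glues to one for $\Sigma$, and the glued projection preserves $\ell_\gamma$. For disconnected surfaces we take products.

**Lemma 3.1** There are projections $P_\Sigma$, equivariant under all mapping classes including those permuting the boundaries, and numbers $\delta_\Sigma>0$ independent of $G$, with the following property. Where $\ell_\gamma<\delta_\Sigma$, the projection $P_\Sigma$ is glued from $P_{\Sigma'}$.

*Proof: Local construction:* Extend the Fenchel–Nielsen coordinates other than the $\ell_j$ from the body to even functions on $Y$. Since $Z^n$ acts properly, we can average them so that they transform as on the body. This gives a projection $P_0$.

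Choose an invariant Riemannian metric on the level sets of $(\ell_1,\dots,\ell_n)$ in $\hat{\mathcal T}$. Let $P_i$ be projections, and let $\varphi_i$ be a locally finite family of $Z^n$-invariant functions with sum $1$. Then exactly one projection $P$ satisfies
$$\sum_i\varphi_i\exp_P^{-1}(P_i)=0.$$
This follows by induction on the nilpotency index. If $P$ solves the equation modulo the $r$-th power of the nilradical, adding the left side to $P$ gives the unique solution modulo the next power. By uniqueness this barycentre inherits all symmetries of the data.

The boundary twists fix every projection, and modulo them the mapping class group acts properly on $\hat{\mathcal T}/A^n$. So a barycentre of the translates of $P_0$ is equivariant.

*Global construction:* We use induction on $2g-2+n$. Take $\delta$ smaller than all $\delta_{\Sigma'}$, and so small that geodesics of length less than $\delta$ are disjoint. Where some $\ell_\gamma<\delta$, glue a projection from $P_{\Sigma'}$. Two short curves give the same result, namely the projection glued from the surface cut along both. Form the barycentre with the equivariant projection above, using an invariant weight equal to $1$ where some $\ell_\gamma\le\delta/2$. Put $\delta_\Sigma=\delta/2$. $\Box$

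Since $P$ is a proper submersion, there is a unique smooth even form $\Omega_\Sigma(\boldsymbol\lambda)$ on $\hat{\mathcal T}$ such that
$$\int_Y\chi_{\boldsymbol\lambda}\;\iota(e^\Lambda)P^*\sigma\;\nu=\int_{\hat{\mathcal T}}\sigma\,e^\omega\,\Omega_\Sigma(\boldsymbol\lambda)\tag{2}$$
for all compactly supported even forms $\sigma$.

**Proposition 3.2** $\Omega_\Sigma(\boldsymbol\lambda)$ is the pullback of a closed form on $\mathcal M$. Where $\ell_\gamma<\delta_\Sigma$ we have
$$\Omega_\Sigma(\boldsymbol\lambda)=\sum_{\lambda'}\Omega_{\Sigma'}(\boldsymbol\lambda,\lambda',\lambda')\big|_{\ell'=\ell''},$$
with convergence of all derivatives on compact sets.

*Proof:* By lemma 1.3 (i) and (ii), the modular field of $\chi_{\boldsymbol\lambda}\nu$ is tangent to the $K^n$-orbits. So (1) shows that $\Omega$ is closed. It is $\hat\Gamma$-invariant because $P$ is equivariant.

Let $v_j$ be the Hamiltonian field of $\ell_j$. Both on $Y$ and on $\hat{\mathcal T}$ it generates the $j$-th factor $A$. The left side of (2) vanishes on $d\ell_j\wedge\sigma-\iota_{v_j}\sigma$. The right side then gives $\int\sigma\,e^\omega\iota_{v_j}\Omega=0$ for all $\sigma$. Hence $\Omega$ is basic.

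For the gluing formula, extend a test form on $\hat{\mathcal T}_\Sigma=\{\ell'=\ell''\}/A$ to an $A$-basic form on $\hat{\mathcal T}_{\Sigma'}$. By lemma 1.3 (iii), the left side of (2) for $\Sigma$ is the left side for $\Sigma'$, taken modulo $A$ and with $\delta(\ell'-\ell'')\delta(k'k'')$ inserted. The remaining integrand is $K\times K$-invariant. So by Peter–Weyl we may replace $\delta(k'k'')$ by $\sum\chi_{\lambda'}(k')\chi_{\lambda'}(k'')$. Since $n\geq1$, the map $(P,k'k'')$ is a submersion. The series is therefore the Fourier series of a smooth function on $K$, and it converges as stated. Finally, inserting $\delta(\ell'-\ell'')$ and dividing by $A$ on the right side of (2) is symplectic reduction to $\hat{\mathcal T}_\Sigma$. $\Box$

**Theorem 3.3 (Volume classes)** The forms $\Omega_\Sigma$ define classes $\Omega_{g,n}(\boldsymbol\lambda)\in H^{\rm even}(\overline{\mathcal M}_{g,n},\mathbb C)$, symmetric in the marked points, with the following properties.

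(i) **Splitting:** the pullback of $\Omega_{g,n}(\boldsymbol\lambda)$ under a gluing map is $\sum_{\lambda'}\Omega_{\Sigma'}(\boldsymbol\lambda,\lambda',\lambda')$.

(ii) **Convergence:** let $\partial$ be the class of the boundary. For small $\varepsilon$,
$$V^\varepsilon_{g,n}(b;\boldsymbol\lambda)=\int_{\overline{\mathcal M}_{g,n}}\Omega_{g,n}(\boldsymbol\lambda)\exp\Big(2\pi^2\kappa_1+\tfrac12\sum b_j^2\psi_j-\tfrac12\varepsilon^2\partial\Big).$$
In particular $V_{g,n}$ exists.

*Proof:* Let $\mathcal M^\varepsilon(b)$ consist of the surfaces with boundary lengths $b$ and all interior $\ell_\gamma\ge\varepsilon$. Collapse the twist circles on its faces. The result is a symplectic cut of the Deligne–Mumford compactification. Fenchel–Nielsen coordinates identify it with $\overline{\mathcal M}_{g,n}$, continuously in $(b,\varepsilon)$, and the faces become the boundary divisors. By the formula of Wolpert and Mirzakhani [Mi] and the Duistermaat–Heckman theorem, the class of $\omega$ is the exponent in (ii).

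The forms on $\mathcal M^\varepsilon(b)$ whose restriction to each face is basic for its twist circle are a fine resolution of the constants on the collapsed space. By Stokes' theorem, integrating them evaluates on the fundamental class. By proposition 3.2, $\Omega_\Sigma$ is such a form. Its class does not depend on $(b,\varepsilon)$, since it is closed on all of $\mathcal M$. Restriction to a face gives (i). Since $P$ preserves the short lengths, the cutoff in definition 1.2 is a pullback under $P$. So (2) gives (ii). $\Box$

## 4 Smooth surfaces

Let $\mathcal M^1_{g,n}$ be the moduli space of smooth pointed curves with a tangent direction at the first point.

**Proposition 4.1** Let $\lambda_1=\lambda$ be regular. On $\mathcal M^1_{g,n}$ the class $\Omega_{g,n}(\boldsymbol\lambda)$ vanishes unless all $\lambda_j=\lambda$. In that case it equals $C_{g,n}\mathcal K^\lambda_{g,n}$, with $C_{g,n}\neq0$ independent of $\lambda$.

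*Proof: Step I: fixing the other boundaries.* For $j\ge2$ fix lengths $b_j$ and regular elements $t_j\in T$. Let $S\simeq\mathcal M^1_{g,n}$ be the quotient of $\{\ell_j=b_j,\ j\geq 2\}\subset\hat{\mathcal M}$ by the corresponding $n-1$ circles. Let $Y'$ be the quotient of $\{z_j=z(b_j,t_j),\ j\geq2\}\subset Y$ by $(A\times T)^{n-1}$ and $\hat\Gamma$. It is a supermanifold, whose body we call $B$. It inherits $\Lambda$, the action of $K$ at $x_1$, the map $k_1$ and a proper map $P:Y'\to S$. Disintegrating $\nu$ along the submersion $(z_j)_{j\ge2}$ gives it a divergence free measure, again called $\nu$.

Formula (2) on $Y'$, with the single character $\chi_\lambda(k_1)$, defines a closed form $\Omega_t$ on $S$. By Fubini's theorem,
$$\Omega(\boldsymbol\lambda)|_S=\int_{K^{n-1}}\prod_{j\ge2}\chi_{\lambda_j}(t_j)\;\Omega_t\;dt .\tag{3}$$
By Poincaré duality it suffices to test $\Omega_t$ against closed compactly supported forms $\sigma$.

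*Step II: an equivariant cycle.* Let $\varphi$ be the diagonal matrix coefficient of a unit highest weight vector of $V_\lambda$, evaluated at $k_1$. Its average under conjugation is $\chi_\lambda(k_1)/d(\mu)$. Choose root vectors with $\langle e_\theta,f_\theta\rangle=1$, so that $[e_\theta,f_\theta]=i\theta^\sharp$, and put
$$\mathsf r=\tfrac12\sum_{\theta\in R_+}(e_\theta\otimes f_\theta-f_\theta\otimes e_\theta),\qquad\hat\Lambda=\Lambda-\varsigma\,\mathsf r_{Y'} .$$
By the modified Yang–Baxter equation, $\hat\Lambda$ is a complex Poisson bivector. It is that of Fock and Rosly [FR]. Since $P^*\sigma$ is $K$-basic, we may replace $\chi_\lambda$ by $d(\mu)\varphi$ and $\Lambda$ by $\hat\Lambda$ in (2).

The highest weight property gives
$$\nabla^L\varphi=i\varphi\lambda^\sharp+\sum p_\theta e_\theta,\qquad\nabla^R\varphi=i\varphi\lambda^\sharp+\sum p'_\theta f_\theta$$
for some functions $p_\theta,p'_\theta$. It follows that $\mathsf r_{Y'}(d\varphi,\cdot)=\frac12\sum(p_\theta e_\theta+p'_\theta f_\theta)_{Y'}$. By lemma 1.3 (i), $\hat\Lambda(d\varphi,\cdot)=\varsigma\varphi\,(i\lambda^\sharp)_{Y'}$. The modular field of $\mathsf r_{Y'}$ for $\nu$ is $\frac12\sum[e_\theta,f_\theta]_{Y'}=(i\rho^\sharp)_{Y'}$. So the modular field of $\hat\Lambda$ for $\varphi\nu$ is generated by $\xi=-\varsigma i\mu^\sharp$.

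*Step III: localization.* Choose a $K$-equivariant retraction $\operatorname{pr}:Y'\to B$. The map $P$ and the composite $Y'\to B\to S$ are joined by a $K$-invariant path of barycentres. By (1) we may replace the first by the second. Define a $T$-invariant form $\Xi$ on $B$ by
$$\int_B\sigma'\,\Xi=\int_{Y'}\varphi\;\iota(e^{\hat\Lambda})\operatorname{pr}^*\sigma'\;\nu .$$
By (1), $(d-\iota_\xi)\Xi=0$.

The element $\mu^\sharp$ is regular in $\mathfrak k$. So $\xi$ vanishes on $B$ exactly at the representations in $(SL_2(\mathbb R)\times T)/\langle(-1,c)\rangle$. They form finitely many torus bundles $F\to S$ as in section 2, one for each choice of Weyl conjugates of the $t_j$. The normal bundle of $F$ in $B$ is $E_0$. The localization formula of Berline–Vergne and Atiyah–Bott expresses the class of $e^\omega\Omega_t$ as the sum of the classes $d(\mu)\int_{F/S}\Xi/e(E_0)$, up to signs and a constant factor.

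*Step IV: the odd directions.* Along $F$ the bivector $\hat\Lambda$ is block diagonal, and each block is nondegenerate:

- On $TF$ it is inverse to $\omega+\omega_T$.
- The complexified odd tangent bundle is $H^1(\Sigma,\mathfrak g_1)\otimes\mathbb C$. The boundary is acyclic for $\mathfrak g_1$, so the cup product identifies this bundle with $E_1\oplus E_1^*$.
- On opposite root spaces, $\mathsf r$ changes the averaged intersection form into the one with $x_1$ displaced in a single direction. This is perfect by Poincaré–Lefschetz duality, since the other boundaries are acyclic for regular $t_j$.

Near $F$ we thus have a closed form $\hat\omega=\hat\Lambda^{-1}$, and $\varphi\nu$ is $e^H$ times its Liouville measure for a locally defined $H$. By step II, $(d-\iota_\xi)(\hat\omega+H)=0$. In particular $e^H$ is constant on $F$. By Wick's rule, $\Xi=\operatorname{pr}_*e^{\hat\omega+H}$ up to a constant. Here $\operatorname{pr}_*$ is Berezin integration over the odd coordinates $\eta$ together with formal Gaussian integration over the $d\eta$. It commutes with $d-\iota_\xi$ and with restriction to $F$.

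Give $\operatorname{pr}^{-1}(F)$ a $T$-equivariant linear structure, and choose an invariant connection $\nabla$ on $E_1$. Consider the form
$$\omega+\omega_T+H|_F+(d-\iota_\xi)\langle\eta^*,\nabla\eta\rangle .$$
It is equivariantly closed, and it has the same restriction to $F$ as $\hat\omega+H$. By the homotopy formula for the Euler vector field, the difference of the two is $d-\iota_\xi$ of an invariant 1-form. They also have the same $d\eta\,d\eta$ term along $F$, so the Gaussian integral is defined along the segment joining them. Their exponentials therefore have cohomologous images under $\operatorname{pr}_*$. For the displayed form, the integral is the determinant of the equivariant curvature of $\nabla$. We obtain
$$[\Xi|_F]=\text{const}\cdot e^{H|_F}\,e^{\omega+\omega_T}\,e(E_1).$$

*Step V: the constants.* Apply steps I–IV also to the group $G_0$. It has the same $B$, $F$ and $\xi$. The numbers $e^{H|_F}$ for $G$ and $G_0$ differ by the ratio of the odd factor of $\nu$ to the Liouville density of the cup product on $H^1(\Sigma,\mathfrak g_1)$.

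We use Milnor's duality theorem [Ml], in the form applied in [W1]. For a local system with a nondegenerate invariant form and acyclic boundary holonomies $h_j$, the torsion density on $H^1$ is the density of the cup product times $\prod|\det(1-h_j)|^{1/2}$. The factors $J$ in $\nu$ remove exactly this product. So the ratio is constant up to sign. All signs coming from the odd directions are constant too, because all the $F$, for all $t$, lie in the connected space of $T$-valued representations.

Hence there are numbers $c_F$ with
$$[\Omega_t^{G_0}]=\sum_Fc_F\operatorname{Av}\frac1{e(E_0)},\qquad[\Omega^G_t]=\text{const}\cdot\sum_Fc_F\operatorname{Av}\frac{e(E_1)}{e(E_0)} .$$
For $G_0$ the measure $\nu$ is a constant times the product of the Liouville and Haar measures. So the part of degree $0$ of the first formula says that $\sum c_F/e_0$ is a constant times $M_t$. Here $M_t$ is the mean of $\chi_\lambda(k_1)$ over $K^{2g}$ and the conjugacy classes of the $t_j$. By proposition 2.5,
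$$[\Omega_t^G]=\text{const}\cdot M_t\;d(\mu)^{2g-2+n}\,\mathcal K^\lambda_{g,n},$$
with a nonzero constant independent of $\lambda$ and $t$. By Schur orthogonality, $\int\prod_{j\ge2}\chi_{\lambda_j}(t_j)M_t\,dt$ equals $d(\mu)^{2-2g-n}$ if all $\lambda_j=\lambda$, and $0$ otherwise. Now use (3). $\Box$

The part of degree $0$ of the splitting property gives $C_{g,n}=C^{2g-2+n}$ with $C=C_{0,3}$. Complex conjugation replaces $\lambda$ by the dual weight and preserves $y_0$, so $C$ is real. Scaling the Haar measure of $G$ by $C'$ multiplies $\nu$ by $C'^{\,2g-2+n}$. **From now on it is scaled so that $C=1$.**

## 5 Stable surfaces

**Theorem 5.1 (Volumes)** Let $G$ be admissible, $n\ge1$ and $2g-2+n>0$. Let one of $\lambda_1,\dots,\lambda_n$ be a regular weight $\lambda$.

(i) **Classes:** on $\overline{\mathcal M}_{g,n}$ we have $\Omega_{g,n}(\boldsymbol\lambda)=\mathcal K^\lambda_{g,n}$ if all $\lambda_j=\lambda$. Otherwise $\Omega_{g,n}(\boldsymbol\lambda)=0$, and so $V_{g,n}(b;\boldsymbol\lambda)=0$.

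(ii) **Intersection formula:**
$$V_{g,n}(b;\lambda,\dots,\lambda)=\int_{\overline{\mathcal M}_{g,n}}\mathcal K^\lambda_{g,n}\exp\Big(2\pi^2\kappa_1+\tfrac12\sum b_j^2\psi_j\Big).$$

(iii) **Recursion:** put $\mathcal W_{g,n}(w)=\int V_{g,n}(b;\lambda,\dots,\lambda)\prod b_je^{-w_jb_j}db_j$, and $\mathcal W_{0,1}=0$, $\mathcal W_{0,2}=(w_1-w_2)^{-2}$. Then
$$\mathcal W_{g,n}(w_1,w_L)=\operatorname*{Res}_{w=0}\frac{dw}{2y_\lambda(w)(w_1^2-w^2)}\Big(\mathcal W_{g-1,n+1}(w,-w,w_L)+\sum\mathcal W_{g',|L'|+1}(w,w_{L'})\,\mathcal W_{g'',|L''|+1}(-w,w_{L''})\Big).$$
Here $L=\{2,\dots,n\}$, and the sum is over $g'+g''=g$ and $L'\sqcup L''=L$.

*Proof:* (i) We follow Teleman's argument [Te], in a form that allows infinitely many weights. We need the stability theorem of Harer and Looijenga [Lo]. It says that in any fixed range of degrees, and for $h'$ large, $H^*(\mathcal M^1_{h',n'})$ is a polynomial ring in $\psi_2,\dots,\psi_{n'}$ over the stable cohomology. The bound on $h'$ does not depend on $n'$.

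By symmetry we may assume $\lambda_1=\lambda$. Write $\Omega'$ for the asserted value of $\Omega$. It also has the splitting property. We use induction on $2g-2+n$, and work in degrees at most $6g-6+2n$.

Take $h$ large, and consider the bundle of tangent directions at the first point over $\overline{\mathcal M}_{g+h,n}$. Call the irreducible component through that point **special**. Let $h'$ be the genus of its normalization, and $n'$ the number of marked points and node branches on it. Let $U_0$ be the open set where $h'\ge h$ and $2h'-2+n'>2h$. Put $Q=\mathcal M^1_{h,2}\times\overline{\mathcal M}_{g,n}$. Then $U=U_0\cup Q$ is open, and $Q$ is closed in $U$.

Filter $U_0$ by open sets, according to decreasing $2h'-2+n'$ and then increasing number of self-nodes of the special component. The strata are finite quotients of products
$$\mathcal M^1_{h',n'}\times\prod_i\overline{\mathcal M}_{g_i,n_i},\qquad\sum_i(2g_i-2+n_i)<2g-2+n .$$
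Apply the splitting property on such a stratum. By proposition 4.1, only the term with weight $\lambda$ at all points of the special component can survive. Every other factor then carries a weight $\lambda$. So $\Omega=\Omega'$ on the stratum, by induction.

The Euler class of the normal bundle of a stratum is, up to sign, a product of sums of two $\psi$ classes. In each sum at least one class belongs to the special component. By stability, this Euler class is not a zero divisor in our range of degrees. The Gysin sequences now show, stratum by stratum, that $\Omega=\Omega'$ on $U_0$.

Hence on $U$ the difference $\Omega-\Omega'$ is a Gysin image from $Q$. Its restriction to $Q$ is
$$\mathcal K^\lambda_{h,2}\otimes(\Omega-\Omega')_{g,n},$$
and this is therefore divisible by the sum $\psi'+\psi''$ at the node. The class $\mathcal K^\lambda_{h,2}$ is invertible because $\lambda$ is regular. The class $\psi'$ on $\mathcal M^1_{h,2}$ is a free variable. Substituting $\psi'=-\psi''$ gives $(\Omega-\Omega')_{g,n}=0$.

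(ii) follows from (i) and theorem 3.3 (ii).

(iii) We use Eynard's theorem [Ey]. Let $y=\sum y_kw^{2k+1}$ with $y_0\neq0$, and write $\sum(2k+1)!!\,y_kx^k=y_0\exp(-\sum t_mx^m)$. Then the displayed recursion for $y$ is solved by the Laplace transforms of
$$y_0^{2-2g-n}\int_{\overline{\mathcal M}_{g,n}}\exp\Big(\sum t_m\kappa_m+\tfrac12\sum b_j^2\psi_j\Big).$$
For $y_\lambda$ we have $t_1=s_1+2\pi^2$, and $t_m=s_m$ for $m\geq2$. $\Box$

For example,
$$V_{0,3}=\frac{\prod a_\beta^2}{d(\mu)},\qquad V_{1,1}=\frac{\prod a_\beta^2}{d(\mu)}\cdot\frac{b^2+4\pi^2-6\sum a_\beta^{-2}}{48}.$$

## 6 The remaining weights

The recursion involves only $1/y_\lambda$, which is polynomial in the $a_\beta$. So it makes sense for all weights. For two families of groups we can reach the non-regular weights by deformation.

Let $G=D(2,1;\alpha)$ with $\alpha\ne0,-1$. Then $K=SU(2)\times SU(2)$ and $\Pi=\{\beta_1\pm\beta_2\}$, where
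$$(\beta_1,\beta_1)=\frac1{4(1+\alpha)},\qquad(\beta_2,\beta_2)=\frac\alpha{4(1+\alpha)}.$$
Let $V_\lambda$ be the product of the representations of dimensions $2J_1$ and $2J_2$.

**Corollary 6.1 (Large $N=4$)** For all weights, the volumes of $D(2,1;\alpha)$ vanish unless $\lambda_1=\dots=\lambda_n$. For equal weights they satisfy the recursion of theorem 5.1 (iii) with
$$y(w)=\frac{2J_1J_2\,\sin2\pi w}{\pi\,(a_+^2-w^2)(a_-^2-w^2)},\qquad a_\pm=\frac{J_1\pm\alpha J_2}{1+\alpha}.$$

*Proof:* A given weight is regular for all but at most two values of $\alpha$. The numbers $V^\varepsilon_{g,n}(b;\boldsymbol\lambda)$ depend continuously on $\alpha$. By theorem 3.3 they are polynomials of bounded degree in $\varepsilon^2$, on an interval independent of $\alpha$. So the volumes are continuous in $\alpha$. The scaling of the Haar measure is continuous too, as one sees from $V_{0,3}$ at a regular weight. Now pass to the limit in theorem 5.1. $\Box$

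In terms of the energy $E=(\mu,\mu)-w^2$, this curve is, up to normalization, the disk density of [HST] on which the matrix model of [JK] and [AJS] is built. So the polynomials of that model are the volumes, in every genus and for any number of boundaries.

**Corollary 6.2** For $SU(1,1|m)$ and $PSU(1,1|2)$, the vanishing for unequal weights and the recursion hold for all weights.

*Proof:* For $PSU(1,1|2)$ every weight is regular. For $SU(1,1|m)$ with $m\neq2$ we have $K=U(m)$. Multiply all $\chi_{\lambda_j}$ by $\det^q$. On the body $\prod\det k_j=1$, so $(\prod\det k_j)^q$ is a polynomial in $q$. Hence the classes and the volumes are polynomials in $q$. So is the solution of the recursion. All but finitely many $q\in\mathbb Z$ give regular weights, and theorem 5.1 applies to these. $\Box$

For $m=1$ we get $a_\beta=q/2$, which is the curve of [TW]. In this case the negative powers of $q$ in $\mathcal K^\lambda_{g,n}$ must vanish. In each degree above $2g-2+n$, the lowest power gives the relation among kappa classes conjectured by Kazarian and Norbury and proved in [CGG]. This is an independent check of theorem 5.1.

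Two cases are not treated here. The first is that of boundaries all carrying non-regular weights of $F(4)$, of $OSp(2m|2)$ with $m\geq3$, or of $OSp(4^*|2m)$ with $m\geq2$. The second is that of odd $N$. In both, the Euler class of the odd moduli is nilpotent, and the argument of section 5 does not apply.
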